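\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dW}{d_{\mathrm W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\bary}{bar}
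\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Splitting of Lyapunov spectra: polynomial lower bounds for all gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a quantitative form of the simplicity theorem of Guivarc'h--Raugi and Gol'dsheid--Margulis. For probability measures supported in a fixed compact subset of $\GL(d,\R)$, every gap between consecutive Lyapunov exponents is at least a power of the Wasserstein distance to the measures that are not Zariski dense. A similar bound holds for independent matrices with varying laws. In particular, noise of size $\varepsilon$, even Bernoulli noise, separates all singular values of an arbitrary product of matrices from a compact set, at a rate polynomial in $\varepsilon$. The proof rests on a Pythagorean inequality for barycentres of random conformal structures.
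\end{abstract}

\tableofcontents

\section{Introduction and main results}

Fix $d\ge 2$ and give $G=\GL(d,\R)$ the distance defined by the operator norm. We write $\sigma_1(g)\ge\dots\ge\sigma_d(g)$ for the singular values of $g$. A compactly supported probability measure $\mu$ on $G$ has \emph{Lyapunov exponents}
\[
\lambda_i(\mu)=\lim_{n\to\infty}\frac1n\log\sigma_i(g_n\cdots g_1)\quad\text{almost surely},
\]
where the $g_n$ are independent with law $\mu$. The \emph{Wasserstein distance} $\dW(\mu,\mu')$ is the supremum of $\int\varphi\,d(\mu-\mu')$ over bounded $1$-Lipschitz functions $\varphi$.

Call a set $S\subset G$ \emph{dense} if $S$ and the centre of $G$ generate a Zariski dense subgroup. Let $\cN$ be the set of compactly supported probability measures whose support is not dense. By Guivarc'h, Raugi~\cite{GR} and Gol'dsheid, Margulis~\cite{GM}, the Lyapunov exponents of any $\mu\notin\cN$ are distinct. Our first result says how far apart they must be.

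\begin{main}\label{thmA}
There is $B=B(d)>0$ with the following property. For every compact set $K\subset G$ there is $c>0$ such that every probability measure $\mu$ supported in $K$ satisfies
\[
\lambda_i(\mu)-\lambda_{i+1}(\mu)\ \ge\ c\,\dW(\mu,\cN)^{B}\qquad\text{for } i=1,\dots,d-1 .
\]
\end{main}

The right-hand side is positive whenever $\mu\notin\cN$, and no bound better than a power law is possible (Remarks~\ref{rmk:open} and~\ref{rmk:power}). Nothing is assumed about the number of atoms, their weights, or the arithmetic of the entries.

Theorem~\ref{thmA} is a converse to the known moduli of continuity. For instance, let $\mu$ be semisimple with one-point Lyapunov spectrum. Together with the theorem of Liu, Viana~\cite{LV}, it gives
\[
c\,\dW(\mu',\cN)^B\ \le\ \lambda_i(\mu')-\lambda_{i+1}(\mu')\ \le\ C\,|\log \dW(\mu',\mu)|^{-\gamma}
\]
for all $\mu'$ near $\mu$ with support in a given compact set.

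The proof does not use stationarity. Let $\cN^*\supset\cN$ be the set of compactly supported probability measures whose support $S$ is such that $S^{-1}S$ is not dense. Equivalently, $S$ lies in a coset of a proper algebraic subgroup containing the centre.

\begin{main}\label{thmB}
There is $B=B(d)>0$ with the following property. For every compact set $K\subset G$ there is $c>0$ such that, if $g_1,g_2,\dots$ are independent and their laws $\mu_n$ are supported in $K$ and satisfy $\dW(\mu_n,\cN^*)\ge\eta>0$, then $\kappa=c\,\eta^B$ satisfies
\begin{equation}\label{eq:main}
\PP\left[\log\frac{\sigma_i(g_n\cdots g_1)}{\sigma_{i+1}(g_n\cdots g_1)}\le\kappa n\right]\le 3e^{-\kappa n}\qquad\text{for all } n\ge1
\end{equation}
and all $i=1,\dots,d-1$.
\end{main}

The method applies to random perturbations of arbitrary deterministic sequences. By a \emph{noise} in a finite-dimensional vector space we mean a sequence of independent, identically distributed, bounded random vectors whose law is not carried by an affine hyperplane. Vectors with independent $\pm1$ coordinates are an example. Let $J_W$ be the adjacency matrix of the path $\{1,\dots,W\}$, and for $v\in\R^W$ put
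\[
T(v)=\begin{pmatrix}\diag(v)-J_W&-I\\ I&0\end{pmatrix}\in\Sp(2W,\R).
\]
These are the transfer matrices of Schr\"odinger operators on the strip $\mathbb Z\times\{1,\dots,W\}$, with $v$ equal to the energy minus the potential.

\begin{main}\label{thmC}
\begin{enumerate}[label=(\roman*)]
\item Let $K\subset G$ be compact and let $(X_n)$ be a noise in the space of $d\times d$ matrices. There are $c,\varepsilon_0>0$ such that, for every sequence $(A_n)$ in $K$ and every $\varepsilon\in(0,\varepsilon_0]$, the matrices $g_n=A_n+\varepsilon X_n$ satisfy \eqref{eq:main} for $1\le i<d$, with $\kappa=c\,\varepsilon^{B}$ and $B=B(d)$.
\item Let $R>0$ and let $(\omega_n)$ be a noise in $\R^W$. There is $c>0$ such that, for every sequence $(v_n)$ in $[-R,R]^W$ and every $\varepsilon\in(0,1]$, the matrices $g_n=T(v_n+\varepsilon\omega_n)$ satisfy \eqref{eq:main} for $1\le i\le W$, with $\kappa=c\,\varepsilon^{B}$ and $B=B(W)$.
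\end{enumerate}
\end{main}

In (ii) one has $\sigma_{W+1}=\sigma_W^{-1}$, so the $W$ largest singular values all grow exponentially. If the background $(A_n)$ or $(v_n)$ is itself an ergodic process independent of the noise, we may condition on it. It follows that the perturbed cocycle has simple Lyapunov spectrum, with all gaps at least $c\,\varepsilon^B$.

Finally, we obtain an effective form of Le Page's theorem, which bounds how fast the H\"older exponent can degenerate near $\cN$.

\begin{main}\label{thmD}
There is $B=B(d)>0$ with the following property. For every compact set $K\subset G$ there are $c,C>0$ such that, for all probability measures $\mu\notin\cN$ and $\mu'$ supported in $K$, and all $i$,
\[
|\lambda_i(\mu')-\lambda_i(\mu)|\le C\,\dW(\mu',\mu)^{\beta},\qquad \beta=c\,\dW(\mu,\cN)^B .
\]
\end{main}

\subsection{Context}

Much is known about how slowly a degenerate Lyapunov spectrum opens up under perturbation. Continuity of the exponents was proved by Bocker, Viana~\cite{BV} for $d=2$ and by Avila, Eskin, Viana~\cite{AEV} in general. Le Page~\cite{LP} proved H\"older continuity under irreducibility and contraction. Tall, Viana~\cite{TV} found pointwise moduli of continuity at all measures in dimension two. In higher dimension, Liu, Viana~\cite{LV} treat semisimple one-point spectra, while Barrientos~\cite{Bar} and Barreto, S\'anchez, Tall, Viana~\cite{BSTV} treat simple exponents.

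Lower bounds have been harder to find. The theorem of Furstenberg~\cite{Fur}, which gives $\lambda_1>\lambda_d$, has quantitative proofs through unitary representations or entropy, going back to Virtser~\cite{Vir} and Ledrappier~\cite{Led}. Goldsheid~\cite{Gol} and Gorodetski, Kleptsyn~\cite{GK} extended them to non-stationary products. These arguments control the growth of the norm and do not isolate an individual gap.

The proofs in \cite{GR,GM} do reach every gap, but they rely on limits of martingales and give no rate. The pivoting method of Gou\"ezel~\cite{Gou}, developed for matrices by P\'eneau~\cite{Pen}, gives a rate in terms of the probability of a family of strongly contracting words. Near $\cN$ such words may be long, and the probability of a given word is exponentially small in its length. Perturbative expansions, such as that of Schulz-Baldes~\cite{SB} on the strip, require an explicit unperturbed system.

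The closest earlier results concern absolutely continuous noise added to an arbitrary bounded sequence. Atnip, Froyland, Gonz\'alez-Tokman, Quas~\cite{AFGQ} bounded all gaps below independently of the sequence, with explicit bounds for $d=2,3$. Bednarski, DeWitt, Quas~\cite{BDQ} obtained the optimal order $\varepsilon^2$ in all dimensions, using entropy along the fibres of flag manifolds (compare Lessa~\cite{Les}). For atomic laws this entropy can vanish while the gap is positive, because a partial flag may determine the whole sequence of matrices.

To our knowledge, Theorem~\ref{thmA} is the first general polynomial bound for individual gaps, and we know of no earlier version of Theorems~\ref{thmB} and~\ref{thmC} that allows singular laws in higher dimension. We do not determine the optimal exponent $B$. For absolutely continuous noise the bound of \cite{BDQ} is sharper than ours, and it does not require the $A_n$ to be invertible.

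\subsection{Outline of the proof}

The mechanism is easiest to see for the ratio $\sigma_1/\sigma_d$. A product $g_1\cdots g_N$ pulls the Euclidean structure back to a random conformal structure $Z$, which is a point in a space of non-positive curvature. Reveal the factors from right to left, and record the barycentre of $Z$ at each step. These barycentres satisfy a Pythagorean inequality. So, if $\sigma_1/\sigma_d$ stays below $e^\Lambda$, most steps move the barycentre by $O(\Lambda/\sqrt N)$. At such a step the random factor nearly carries one fixed conformal structure to another. This is a quadratic equation on its entries, and a non-degenerate law cannot nearly satisfy it. Hence $\Lambda$ grows like a power of $N$.

The general argument has four stages.

\begin{enumerate}
\item Random walk estimates (Section~\ref{sec:rw}). The logarithm of the norm is additive along the product, up to errors with exponential tails on a polynomial scale.

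\item Separation of singular values (Section~\ref{sec:sep}). We run the barycentre argument on an $m$-dimensional subspace. It shows that if the top $m$ singular values stay close along a long stretch, then the top $m+1$ stay close along some shorter stretch. Iterating up to $m=d$ gives a contradiction. So $\sigma_1/\sigma_2$ beats the additive errors in polynomial time, and from then on it grows exponentially.

\item Algebraic structure (Section~\ref{sec:alg}). The non-degeneracy used above follows from a lower bound on a moment matrix. A semialgebraic argument compares that bound with the Wasserstein distance to degenerate laws.

\item Conclusion (Section~\ref{sec:proof}). We apply these results to blocks of bounded length, in each exterior power.
\end{enumerate}

Several ingredients have classical models. The first stage makes quantitative Furstenberg's argument that stationary measures do not charge subspaces~\cite{Fur}, and then uses a stopping argument in the style of Hoffmann-J{\o}rgensen~\cite{HJ}. The second is a finite-time relative of the martingale argument of \cite{GR} and of the invariance principle~\cite{Led,AV}. The third uses a dimension count akin to the escape from subvarieties of Eskin, Mozes, Oh~\cite{EMO}.

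% ----------------------------------------------------------------------
\section{Preliminaries}\label{sec:prelim}

This section fixes notation, recalls the facts we need about barycentres, and states the criterion from which all the main results are derived.

\subsection{Singular values and norms}

For a non-zero matrix $M$ let
\[
\gamma_m(M)=\log\frac{\sigma_1(M)}{\sigma_m(M)}\in[0,\infty],
\]
where $\sigma_m(M)=0$ if $m$ exceeds the rank of $M$. For a non-zero matrix $a$ with $d$ columns and $h\in\GL(d,\R)$, let
\[
\loss(a,h)=\log\frac{\|a\|\,\|h\|}{\|ah\|}.
\]

\begin{lemma}\label{lem:basic}
For all $h,h'\in\GL(d,\R)$:
\begin{enumerate}[label=(\roman*)]
\item $0\le\loss(a,h)\le\gamma_d(h)$;
\item $\loss(a,hh')=\loss(a,h)+\loss(ah,h')-\loss(h,h')$;
\item $\gamma_2(hh')\ge\gamma_2(h)+\gamma_2(h')-2\loss(h,h')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) says that $\|a\|\sigma_d(h)\le\|ah\|\le\|a\|\|h\|$, and (ii) follows by expanding the logarithms. For (iii), note that $\gamma_2(h)=2\log\|h\|-\log\|\wedge^2h\|$ and that $\|\wedge^2h\|$ is submultiplicative.
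\end{proof}

\subsection{Conformal structures and barycentres}

Let $\mathcal S_m$ be the space of positive definite quadratic forms on $\R^m$, up to scalar multiples. An injective linear map $M$ from $\R^m$ to a Euclidean space defines a point $[M]\in\mathcal S_m$, the class of $x\mapsto|Mx|^2$. The group $\GL(m,\R)$ acts by $T^*[M]=[MT]$. We use the invariant distance for which $\dist([M],[I])$ is the Euclidean norm of the vector $(\log\sigma_j(M))_j$ with its mean subtracted. Then $\mathcal S_m$ is a Hadamard manifold, and
\begin{equation}\label{eq:dist}
\tfrac12\gamma_m(M)\le\dist([M],[I])\le\sqrt m\,\gamma_m(M).
\end{equation}
By invariance, if $\|M'-M\|\le s\,\sigma_m(M)$ with $s\le1/2$, then $M'$ is injective and
\begin{equation}\label{eq:pert}
\dist([M],[M'])\le 4\sqrt m\,s .
\end{equation}

\begin{thm}[see Sturm {\cite[Sections 4 and 6]{Stu}}]\label{thm:bar}
Let $Z$ be a bounded random point of a Hadamard manifold. The function $z\mapsto\EE\dist(Z,z)^2$ has a unique minimiser $\bary Z$. For every point $z$ and every bounded random point $Z'$ on the same probability space,
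\begin{align}
\EE\dist(Z,z)^2&\ge\EE\dist(Z,\bary Z)^2+\dist(\bary Z,z)^2,\label{eq:pyth}\\
\dist(\bary Z,\bary Z')&\le\EE\dist(Z,Z').\label{eq:contr}
\end{align}
\end{thm}

By uniqueness, barycentres commute with isometries.

\subsection{A criterion for a gap}

Define $\theta_{d-1}=1/10$ and then, for $k=d-1,\dots,1$,
\[
q_k=\lceil4/\theta_k\rceil,\qquad\theta_{k-1}=q_k^{-2}.
\]
Put $q=q(d)=q_1$, the largest of the $q_k$.

\begin{defn}\label{def:nd}
Let $0<\delta<1$. A random matrix $g\in\GL(d,\R)$ is \emph{$\delta$-nondegenerate} if:
\begin{enumerate}[label=(N\arabic*)]
\item for all unit vectors $x_1,y_1,\dots,x_q,y_q$,
\[
\PP\big[\,|\langle y_j,gx_j\rangle|\ge\delta\text{ for all }j\,\big]\ge\delta;
\]
\item for $2\le m\le d$, every $m\times d$ matrix $A$ and every $d\times m$ matrix $F$,
\[
\PP\big[\sigma_m(AgF)\le(1-\delta)\,\sigma_1(AgF)\big]\ge\delta.
\]
\end{enumerate}
\end{defn}

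These are quantitative substitutes for strong irreducibility and for contraction, respectively.

\begin{thm}\label{thm:crit}
Let $\Theta\ge2$. There is $c=c(d,\Theta)>0$ such that, if $g_1,g_2,\dots$ are independent and $\delta$-nondegenerate, with $\|g_n\|,\|g_n^{-1}\|\le\Theta$, then $\kappa=c\,\delta^{12\cdot10^d}$ satisfies
\[
\PP\big[\gamma_2(g_1\cdots g_n)\le\kappa n\big]\le3e^{-\kappa n}\qquad\text{for all }n\ge1.
\]
\end{thm}

The order of multiplication is immaterial, since for fixed $n$ the factors can be relabelled. The theorem is proved in the next two sections. There we assume its hypotheses and write
\[
h_{s,t}=g_{s+1}\cdots g_t,\qquad h_{s,s}=I.
\]
The letters $c,C$ denote positive constants that depend only on $d$ and $\Theta$.

% ----------------------------------------------------------------------
\section{Random walk estimates}\label{sec:rw}

Only condition (N1) is used in this section.

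\subsection{Escape from hyperplanes}

Condition (N1) gives a small probability of avoiding several hyperplanes at once. We first turn this into a large probability of avoiding one.

\begin{lemma}\label{lem:escape}
There is an integer $t_*\le C/\delta$ such that, for all $s\ge0$ and all unit vectors $x,y$,
\[
\PP\big[\,|\langle y,h_{s,s+t_*}x\rangle|\ge e^{-C/\delta}\big]\ge9/10 .
\]
\end{lemma}

\begin{proof}
Apply independent matrices satisfying our hypotheses to $x$, one after another, and let $\nu_t$ be the law of the normalised image after $t$ steps. For a subspace $S$, let $S(\rho)$ be the set of unit vectors within distance $\rho$ of $S$. Put
\[
m_k(t,\rho)=\sup_{\dim S=k}\nu_t(S(\rho)).
\]
We claim that for $0\le k\le d-1$ there are $t_k\le C/\delta$ and $\rho_k\ge e^{-C/\delta}$, depending only on $d,\Theta,\delta$, such that
\begin{equation}\label{eq:claim}
m_k\big(t,\rho_k\Theta^{-2(t-t_k)}\big)\le\theta_k\qquad\text{for all }t\ge t_k .
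\end{equation}
The case $k=d-1$, applied to $S=y^\perp$, proves the lemma with $t_*=t_{d-1}$, because $|h_{s,s+t_*}x|\ge\Theta^{-t_*}$.

For $k=0$ take $t_0=0$ and $\rho_0=1/2$. Assume the claim for $k-1$. Put $\delta'=\delta/\Theta$ and
\[
r_t=\tfrac13\delta'\rho_{k-1}\Theta^{-2(t-t_{k-1})}\qquad(t\ge t_{k-1}).
\]
Say that two $k$-dimensional subspaces are \emph{separated} if one of them contains a unit vector at distance at least $\delta'$ from the other. As the dimensions agree, the two subspaces play symmetric roles in this condition.

Let $S,S'$ be separated. There is a unit vector $y\perp S'$ whose projection to $S$ has length at least $\delta'$. If $v\in S(r_t)\cap S'(r_t)$ and $v'$ is the projection of $v$ to $S$, then $|\langle y,v'\rangle|\le2r_t$. So $v$ lies within $3r_t/\delta'$ of the $(k-1)$-dimensional subspace $S\cap y^\perp$. The induction hypothesis gives
\[
\nu_t\big(S(r_t)\cap S'(r_t)\big)\le\theta_{k-1}.
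\]

Call $S$ \emph{heavy} if $\nu_t(S(r_t))\ge\theta_k/2$. There cannot be $q_k$ pairwise separated heavy subspaces, since the union of their neighbourhoods would have mass at least $q_k\theta_k/2-q_k^2\theta_{k-1}/2>1$. Let $S_1,\dots,S_p$ be a maximal pairwise separated family of heavy subspaces, so that $p<q$.

Let $S$ be any $k$-dimensional subspace and let $g$ be the next matrix. If $gv/|gv|\in S(r_{t+1})$ for a unit vector $v$, then $v\in(g^{-1}S)(r_t)$. Hence
\[
\nu_{t+1}(S(r_{t+1}))\le\EE\,\nu_t\big((g^{-1}S)(r_t)\big).
\]
Choose unit vectors $y\perp S$ and $x_j\in S_j$. By (N1), with probability at least $\delta$ we have $|\langle y,gx_j\rangle|\ge\delta$ for all $j$. In that case every $x_j$ is at distance at least $\delta'$ from $g^{-1}S$, so $g^{-1}S$ is not heavy, by maximality. Therefore
\[
m_k(t+1,r_{t+1})\le(1-\delta)\,m_k(t,r_t)+\delta\theta_k/2 .
\]
This proves \eqref{eq:claim} with $t_k=t_{k-1}+\lceil\delta^{-1}\log(2/\theta_k)\rceil$ and $\rho_k=r_{t_k}$.
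\end{proof}

\subsection{Almost multiplicativity of the norm}

\begin{prop}\label{prop:loss}
There is $L$ with $1/\delta\le L\le C/\delta$ such that, for every non-zero matrix $a$ with $d$ columns, all $s\le t$ and all $z\ge0$,
\[
\PP\big[\loss(a,h_{s,t})>z\big]\le9e^{-z/L}.
\]
In particular, $\EE\loss(a,h_{s,t})\le9L$.
\end{prop}

\begin{proof}
We first find $L_0=C/\delta\ge\max(1/\delta,2\log\Theta)$ such that
\begin{equation}\label{eq:base}
\PP\big[\loss(a,h_{s,t})>L_0\big]\le1/10\qquad\text{for all }a,s,t .
\end{equation}
If $t-s\le t_*$, the loss is at most $2t_*\log\Theta$. Otherwise write $h_{s,t}=h'h''$ with $h'=h_{s,s+t_*}$, and condition on $h''$. Let $y$ be a top right singular vector of $a$, and $x$ a top left singular vector of $h''$. Then
\[
\|ah'h''\|\ge\|a\|\,\|h''\|\,|\langle y,h'x\rangle|\ge\Theta^{-t_*}\|a\|\,\|h_{s,t}\|\,|\langle y,h'x\rangle| ,
\]
and \eqref{eq:base} follows from Lemma~\ref{lem:escape}.

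Now put $D_u=\loss(a,h_{s,u})$. Given $z\ge0$, let $\tau$ be the first time $u\ge s$ with $D_u>z$. We have $D_s=0$, and $D_{u+1}-D_u\le L_0$ by Lemma~\ref{lem:basic}. So $z<D_\tau\le z+L_0$. On the event $\{\tau\le t\}$,
\[
D_t=D_\tau+\loss(ah_{s,\tau},h_{\tau,t})-\loss(h_{s,\tau},h_{\tau,t}).
\]
Both losses are non-negative, and \eqref{eq:base} applies to each of them conditionally on the past up to time $\tau$. Thus
\[
\PP[D_t>z+2L_0]\le\tfrac1{10}\PP[\tau\le t],\qquad\PP[D_t>z-L_0]\ge\tfrac9{10}\PP[\tau\le t].
\]
It follows by induction that $\PP[D_t>3jL_0]\le9^{-j}$ for all $j\ge0$. Take $L=3L_0$.
\end{proof}

% ----------------------------------------------------------------------
\section{Separation of singular values}\label{sec:sep}

From now on $L$ is the number given by Proposition~\ref{prop:loss}.

\subsection{Enlarging a cluster of singular values}

The following proposition is the central step of the paper.

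\begin{prop}\label{prop:step}
There are $C_1,N_0$, depending only on $d$ and $\Theta$, with the following property. Let $2\le m\le d$ and $N\ge N_0$, and suppose that $0\le\Lambda\le N^{1/20}$ and $L\le N^{1/20}$. If
\[
\PP\big[\gamma_m(h_{s,s+N})>\Lambda\big]\le N^{-2}\qquad\text{for some }s,
\]
then $n=\lfloor N^{1/10}\rfloor$ satisfies
\[
\PP\big[\gamma_{m+1}(h_{t,t+n})>\Lambda+C_1L\log N\big]\le n^{-2}\qquad\text{for some }t .
\]
\end{prop}

The case $m=d$ is included. There $\gamma_{d+1}=\infty$, so the conclusion is false and the hypothesis cannot hold.

\begin{proof}
We may assume that $s=0$. Write $h=h_{0,N}$.

\medskip\noindent\emph{Step 1: choice of a frame.}
Let $E:\R^m\to\R^d$ be the isometric embedding whose columns are the top $m$ right singular vectors of $h$. For any isometric embedding $F_0:\R^m\to\R^d$,
\[
\sigma_m(hF_0)\ge\sigma_m(h)\,\sigma_m(E^TF_0)\ge\sigma_m(h)\,|\det E^TF_0| .
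\]
Choose $F_0$ at random with the rotation invariant law. The law of the determinant does not depend on $E$. The determinant is a polynomial in $F_0$ that does not vanish identically on any component of the Stiefel manifold, so its modulus is less than $\rho$ with probability at most $C\rho^c$. By Fubini's theorem we can fix $F_0$ so that
\begin{equation}\label{eq:frame}
\PP\big[\sigma_m(hF_0)<e^{-\Lambda_1}\|h\|\big]\le2N^{-2},\qquad\Lambda_1=\Lambda+C\log N .
\end{equation}
Let $Z=[hF_0]\in\mathcal S_m$. By \eqref{eq:dist}, the distance from $Z$ to $[I]$ is always at most $CN$, and it is at most $C\Lambda_1$ outside the event in \eqref{eq:frame}. Hence $\EE\dist(Z,[I])^2\le C\Lambda_1^2$.

\medskip\noindent\emph{Step 2: a window where the barycentre hardly moves.}
Let $b_t$ be the barycentre of the conditional law of $Z$ given $g_{t+1},\dots,g_N$. If $t<u$, then $b_u$ is a function of these variables. Applying \eqref{eq:pyth} conditionally, we get
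\[
\EE\dist(b_t,b_u)^2\le\EE\dist(Z,b_u)^2-\EE\dist(Z,b_t)^2 .
\]
Moreover, $\EE\dist(Z,b_u)^2\le\EE\dist(Z,[I])^2$ for every $u$. Sum over $\lfloor N/(n+1)\rfloor\ge cN^{9/10}$ consecutive windows of length $n+1$. We find $t$ and $u=t+n+1\le N$ such that
\begin{equation}\label{eq:quiet}
\EE\dist(b_t,b_u)\le C\Lambda_1N^{-9/20}.
\end{equation}
Write
\[
hF_0=a\,w\,g\,F,\qquad a=h_{0,t},\quad w=h_{t,t+n},\quad g=g_u,\quad F=h_{u,N}F_0 .
\]
Let $g'$ be a copy of $g$, independent of everything else, and put $Z'=[awg'F]$. Let $b_t'$ be obtained from $b_t$ by replacing $g$ with $g'$. Thus $b_t$ and $b_t'$ are the barycentres of $Z$ and $Z'$ with respect to $a$ alone. The point $b=b_u$ does not depend on $a,w,g,g'$, and \eqref{eq:quiet} also holds for $b_t'$.

\medskip\noindent\emph{Step 3: replacing the window by a matrix of rank $m$.}
Put $\Lambda_2=\Lambda_1+4L\log N+\log\Theta$ and consider the event
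\[
\cG=\big\{\sigma_m(awgF)\ge e^{-\Lambda_2}\|a\|\,\|w\|\,\|F\|\big\}.
\]
Define $\cG'$ in the same way with $g'$. We have $\|h_{u-1,N}\|\ge\|gF\|\ge\|F\|/\Theta$ and
\[
\|h\|=\|a\|\,\|w\|\,\|h_{u-1,N}\|\exp\big(-\loss(a,w)-\loss(aw,h_{u-1,N})\big).
\]
By Proposition~\ref{prop:loss} and \eqref{eq:frame}, each of $\cG$ and $\cG'$ fails with probability at most $20N^{-2}$.

Let $\cE=\{\gamma_{m+1}(w)>\Lambda_2+\log N\}$. Since $\Lambda_2+\log N\le\Lambda+C_1L\log N$, it is enough to prove that $\PP[\cE]\le n^{-2}$.

Let $U:\R^m\to\R^d$ be the isometric embedding whose columns are the top $m$ left singular vectors of $w$. Put
\[
A=U^Tw,\qquad M=AgF,\qquad M'=Ag'F.
\]
Then $\|w-UA\|=\sigma_{m+1}(w)$. So, on $\cE\cap\cG$,
\[
\|awgF-aUM\|\le\Theta\,\|a\|\,\sigma_{m+1}(w)\,\|F\|\le\frac\Theta N\,\sigma_m(awgF).
\]
By \eqref{eq:pert}, on this event $aUM$ is injective and
\begin{equation}\label{eq:approx}
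\dist(Z,[aUM])\le C/N .
\end{equation}
Moreover $\sigma_m(M)\ge\sigma_m(aUM)/\|a\|\ge\frac12e^{-\Lambda_2}\|w\|\|F\|$, while $\|M\|\le\Theta\|w\|\|F\|$. The same statements hold for $Z'$ and $M'$ on $\cE\cap\cG'$.

Let $\cW$ be the event that $\cE$ holds, that $M$ and $M'$ are invertible, and that both $\gamma_m(M)$ and $\gamma_m(M')$ are at most $\Lambda_2+\log(2\Theta)$. This event does not depend on $a$, and it contains $\cE\cap\cG\cap\cG'$. Therefore
\begin{equation}\label{eq:W}
\PP[\cE\setminus\cW]\le40N^{-2}.
\end{equation}

\medskip\noindent\emph{Step 4: an almost invariant conformal structure.}
Whenever $M'$ is invertible, put $T=(M')^{-1}M$. Then $aUM=aUM'T$. By \eqref{eq:approx},
\[
\dist(Z,T^*Z')\le C/N\qquad\text{on }\cE\cap\cG\cap\cG'.
\]
Everywhere on $\cW$ we have the crude bound
\[
\dist(Z,T^*Z')\le\dist(Z,[I])+\dist([I],[T])+\dist([I],Z')\le CN .
\]
Hence $\EE[\mathbf 1_{\cW}\dist(Z,T^*Z')]\le C/N$. Neither $\cW$ nor $T$ depends on $a$. So we may take barycentres with respect to $a$, and \eqref{eq:contr} gives
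\[
\EE\big[\mathbf 1_{\cW}\dist(b_t,T^*b_t')\big]\le C/N .
\]
Since $T^*$ is an isometry, this and \eqref{eq:quiet} yield
\begin{equation}\label{eq:inv}
\EE\big[\mathbf 1_{\cW}\dist(b,T^*b)\big]\le C\Lambda_1N^{-9/20}.
\end{equation}

\medskip\noindent\emph{Step 5: use of nondegeneracy.}
Write $b=[R]$ with $R$ positive definite of determinant one. Let $\cE'$ be the event that $\cE$ holds and $M'$ is invertible. It contains $\cW$ and does not depend on $g$. On $\cE'$,
\[
RTR^{-1}=\big(R(M')^{-1}A\big)\,g\,\big(FR^{-1}\big),
\]
and the two outer factors do not depend on $g$. By (N2), the event
\[
\cH=\cE'\cap\big\{\sigma_m(RTR^{-1})\le(1-\delta)\,\sigma_1(RTR^{-1})\big\}
\]
has probability at least $\delta\,\PP[\cE']\ge\delta\,\PP[\cW]$. On $\cH\cap\cW$, the bound \eqref{eq:dist} gives
\[
\dist(b,T^*b)=\dist([I],[RTR^{-1}])\ge\delta/2 .
\]
Using \eqref{eq:W} twice, and then \eqref{eq:inv},
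\[
\delta\,\PP[\cE]\le\PP[\cH\cap\cW]+80N^{-2}\le C\delta^{-1}\Lambda_1N^{-9/20}.
\]
Finally, $\delta^{-1}\le L\le N^{1/20}$ and $\Lambda_1\le CN^{1/20}$. Thus $\PP[\cE]\le CN^{-3/10}\le n^{-2}$ if $N_0$ is large.
\end{proof}

\subsection{A gap appears in polynomial time}

\begin{prop}\label{prop:mean}
There is an integer $n_0\le CL^{4\cdot10^d}$ such that $\EE\,\gamma_2(h_{s,s+n_0})\ge20L$ for every $s\ge0$.
\end{prop}

\begin{proof}
Let $\alpha=10^{-d}$ and $N=\max(N_1,\lceil L^{1/\alpha}\rceil)$, where $N_1$ is a large constant depending on $d$ and $\Theta$. We claim that
\begin{equation}\label{eq:rare}
\PP\big[\gamma_2(h_{s,s+N})>N^{2\alpha}\big]>N^{-2}\qquad\text{for every }s .
\end{equation}
Suppose not, and apply Proposition~\ref{prop:step} successively with $m=2,3,\dots,d$. Each length is the integer part of the tenth root of the previous one, so all lengths used in the hypotheses are at least $cN^{100\alpha}$. All thresholds are at most
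\[
N^{2\alpha}+dC_1N^{\alpha}\log N\le2N^{2\alpha}.
\]
The thresholds and $L$ are therefore smaller than the twentieth root of each length, and the proposition applies at every stage. The last application gives a false conclusion. This proves \eqref{eq:rare}.

Put $n_0=N^4$. To simplify notation take $s=0$, and cut $(0,n_0]$ into $N^3$ intervals $(t,t+N]$. By \eqref{eq:rare} and independence, with probability at least $1-e^{-N}$ one of them has $\gamma_2(h_{t,t+N})>N^{2\alpha}$. For each of them, Lemma~\ref{lem:basic}(iii) gives
\[
\gamma_2(h_{0,n_0})\ge\gamma_2(h_{t,t+N})-2\loss(h_{0,t},h_{t,t+N})-2\loss(h_{0,t+N},h_{t+N,n_0}).
\]
By Proposition~\ref{prop:loss}, these $2N^3$ losses are all at most $4L\log N$, except with probability $18/N$. As $\gamma_2\ge0$ and $L\le N^\alpha$, we conclude that
\[
\EE\,\gamma_2(h_{0,n_0})\ge\tfrac12\big(N^{2\alpha}-16L\log N\big)\ge20L .\qedhere
\]
\end{proof}

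\subsection{Exponential growth of the gap}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $k=\lfloor n/n_0\rfloor$. For $0\le j<k$ put
\[
Y_j=\gamma_2(h_{jn_0,(j+1)n_0})-2\loss(h_{0,jn_0},h_{jn_0,(j+1)n_0}).
\]
By Lemma~\ref{lem:basic}, $|Y_j|\le Cn_0$ and $\gamma_2(h_{0,n})\ge\sum_jY_j-Cn_0$. By Propositions~\ref{prop:loss} and~\ref{prop:mean}, the conditional expectation of $Y_j$ given $g_1,\dots,g_{jn_0}$ is at least $20L-18L\ge2$. The Azuma--Hoeffding inequality yields
\[
\PP\big[\gamma_2(h_{0,n})\le k-Cn_0\big]\le\exp(-ck/n_0^2).
\]
Let $\kappa=c'/n_0^3$ with $c'$ small. If $\kappa n\le1$ there is nothing to prove. Otherwise both $k-Cn_0$ and $ck/n_0^2$ exceed $\kappa n$. Finally, $n_0^3\le C\delta^{-12\cdot10^d}$, and the conclusion persists when $\kappa$ is decreased.
\end{proof}

% ----------------------------------------------------------------------
\section{Algebraic structure of the supports}\label{sec:alg}

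In this section $G$ is either $\GL(d,\R)$ or $\Sp(2W,\R)$ with $d=2W$. Dense subsets are defined as before. Constants may depend on $G$ and on the compact set under consideration.

For $\GL(d,\R)$ let $\rho_i=\wedge^i$, where $1\le i<d$. For $\Sp(2W,\R)$ let $\rho_i$ be the restriction of $\wedge^i$ to the span of the isotropic decomposable $i$-vectors, where $1\le i\le W$. We use the following standard facts (see \cite[Part~A]{BL}). Each $\rho_i$ is irreducible, its matrix entries are homogeneous polynomials of degree $i$, its image contains an element with a simple dominant eigenvalue, and
\begin{equation}\label{eq:wedge}
\gamma_2(\rho_i(g))=\log\frac{\sigma_i(g)}{\sigma_{i+1}(g)} .
\end{equation}
Also, a product of polynomials that are non-zero on $G$ is non-zero on $G$.

\subsection{Moments and nondegeneracy}

Fix an integer $D\ge d\cdot\max_iq(\dim\rho_i)$. Let $\cP$ be the space of restrictions to $G$ of homogeneous polynomials of degree $D$ in the matrix entries. Give it a Euclidean norm, and let $r=\dim\cP$. For a compactly supported probability measure $\mu$ on $G$, put
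\[
\Delta(\mu)=\min\Big\{\Big(\int P^2\,d\mu\Big)^{1/2}:P\in\cP,\ \|P\|=1\Big\}.
\]
Call $S\subset G$ \emph{full} if no non-zero element of $\cP$ vanishes on $S$. Thus $\Delta(\mu)>0$ if and only if $\supp\mu$ is full.

\begin{lemma}\label{lem:nd}
Let $K\subset G$ be compact. If $g$ has law $\mu$ supported in $K$ and $\Delta(\mu)>0$, then every $\rho_i(g)$ is $\delta$-nondegenerate with $\delta=c\,\Delta(\mu)^2$.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(\mu)$, which is bounded above in terms of $K$. Consider a compact family of homogeneous polynomials $P$ of some degree $e\le D$, possibly vector valued, none of which vanishes identically on $G$. Each $P\cdot\tr^{D-e}$ has a component whose norm in $\cP$ is at least $c$. Since the trace is bounded on $K$, we get $\int|P|^2\,d\mu\ge c\Delta^2$. Since $P$ is bounded on $K$,
\begin{equation}\label{eq:pz}
\PP\big[\,|P(g)|\ge c\Delta\,\big]\ge c\Delta^2 .
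\end{equation}

For (N1), apply this to $P(g)=\prod_j\langle y_j,\rho_i(g)x_j\rangle$. No factor vanishes identically, by irreducibility, and all factors are bounded on $K$.

For (N2) we may assume that $\|A\|=\|F\|=1$. Let $P(g)$ be the traceless part of $M^TM$, where $M=A\rho_i(g)F$. Choose $p\in G$ such that $\rho_i(p)$ has a simple dominant eigenvalue. Suitable multiples of $\rho_i(p^n)$ converge to a matrix $xy^T$ of rank one. By irreducibility there are $h,h'\in G$ with $A\rho_i(h)x\ne0$ and $y^T\rho_i(h')F\ne0$. So multiples of $A\rho_i(hp^nh')F$ converge to a matrix of rank one. As $m\ge2$, it follows that $P(hp^nh')\ne0$ for large $n$.

Hence \eqref{eq:pz} applies. It shows that $\sigma_1(M)^2-\sigma_m(M)^2\ge c\Delta$ with probability at least $c\Delta^2$. Since $\sigma_1(M)\le C$, this gives (N2).
\end{proof}

\subsection{Products of dense sets}

Let $\mathrm{ev}(g)\in\cP^*$ be evaluation at $g$, and let $\langle S\rangle$ be the linear span of $\mathrm{ev}(S)$. Then $S$ is full if and only if $\langle S\rangle=\cP^*$. The group $G$ acts linearly on $\cP^*$ on both sides, by $h\cdot\mathrm{ev}(g)\cdot h'=\mathrm{ev}(hgh')$. The stabiliser of a subspace under the left action is Zariski closed and contains the centre.

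\begin{lemma}\label{lem:full}
\begin{enumerate}[label=(\roman*)]
\item If $S_j^{-1}S_j$ is dense for $j=1,\dots,r$, then $S_r\cdots S_1$ is full.
\item If $S$ is dense, then $S^r$ is full.
\item Let $G=\Sp(2W,\R)$ and $\ell=r^2$. If each of $V_1,\dots,V_\ell\subset\R^W$ spans $\R^W$ affinely, then $T(V_\ell)\cdots T(V_1)$ is full.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case let $E_n=\langle S_n\cdots S_1\rangle$, with $E_0=\langle\{I\}\rangle$. Here $S_n=S$ in (ii) and $S_n=T(V_n)$ in (iii). Since $E_n=\sum_{g\in S_n}gE_{n-1}$, the dimension of $E_n$ never decreases, and it increases at most $r-1$ times. If it does not increase at step $n$, then
\begin{equation}\label{eq:stall}
E_n=gE_{n-1}\qquad\text{for every }g\in S_n .
\end{equation}

(i) Some $n\le r$ satisfies \eqref{eq:stall}. Then $E_{n-1}$ is invariant under $S_n^{-1}S_n$, hence under $G$. It contains some $\mathrm{ev}(g)$, so it equals $\cP^*$.

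(ii) Take $n\le r$ satisfying \eqref{eq:stall}. For every $g\in S$ we also have $E_{n-1}g\subset E_n$, with equality by dimension. Let $\Gamma$ be the left stabiliser of $E_{n-1}$. The left stabiliser of $E_n$ is then equal both to $\Gamma$ and to $g\Gamma g^{-1}$. So $S$ normalises $\Gamma$, and by density $\Gamma$ is normal in $G$. Moreover $\Gamma$ contains $S^{-1}S$, which is not central because $G$ is not abelian. A non-central, Zariski closed, normal subgroup containing the centre is all of $G$. We conclude as in (i).

(iii) We first recall why $\mathcal T=T(\R^W)$ is dense, a fact that goes back to \cite{GM}. Put
\[
u(Y)=\begin{pmatrix}I&Y\\0&I\end{pmatrix},\qquad Q=\begin{pmatrix}0&-I\\I&0\end{pmatrix},\qquad\text{so that}\quad T(v)=u(\diag(v)-J_W)\,Q .
\]
The Zariski closure of the group generated by $\mathcal T$ contains $u(Y)$ for all diagonal $Y$. Conjugating by $T(0)^{-1}$ gives the transposes of these matrices. So it contains $\mathrm{SL}(2,\R)^W$, hence $Q$, and hence $u(J_W)$. Its Lie algebra therefore contains the diagonal Cartan subalgebra and the root spaces of $\pm2e_j$ and $\pm(e_j+e_{j+1})$. These generate $\mathfrak{sp}(2W,\R)$.

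Now suppose that \eqref{eq:stall} holds at step $n$. Then $E_n$ is invariant under $T(v)T(v')^{-1}=u(\diag(v-v'))$ for all $v,v'\in V_n$. These differences generate a Zariski dense subgroup of $\R^W$. So $E_n$ is invariant under $u(Y)$ for every diagonal $Y$, and $E_n=gE_{n-1}$ for every $g\in\mathcal T$. Among $r^2$ steps there are $r$ consecutive ones at which the dimension does not increase. At the end of them, $E_n$ contains $\langle\mathcal T^rg\rangle$ for some $g\in G$. This is $\cP^*$, by (ii).
\end{proof}

\begin{rmk}\label{rmk:open}
In $\GL(d,\R)$ we have $\dW(\mu,\cN)>0$ whenever $\mu\notin\cN$. Indeed, a proper algebraic subgroup $\Gamma$ containing the centre satisfies a non-trivial homogeneous equation of degree bounded in terms of $d$. If $\Gamma$ is infinite modulo the centre, the equation expresses that $\Gamma$ normalises its Lie algebra. Otherwise Jordan's theorem gives $j=j(d)$ such that the $j$-th powers of elements of $\Gamma$ commute. Then either $g^j$ is scalar for all $g\in\Gamma$, or all these powers commute with a fixed non-scalar matrix. So, for $D$ large, $S$ is dense if and only if $S^r$ is full. Fullness is witnessed by finitely many points of $S$, and it persists when these points move slightly.
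\end{rmk}

\subsection{The distance to degenerate laws}

The next result is a {\L}ojasiewicz inequality on the space of measures. We write $\mu_\ell*\cdots*\mu_1$ for the law of $g_\ell\cdots g_1$, where the $g_j$ are independent with laws $\mu_j$.

\begin{prop}\label{prop:loj}
Let $K\subset G$ be compact and semialgebraic, and let $\ell\ge1$. There are $C,a>0$ such that, for all probability measures $\mu_1,\dots,\mu_\ell$ on $K$, there exist probability measures $\mu_1',\dots,\mu_\ell'$ on $K$ for which $\supp\mu_\ell'\cdots\supp\mu_1'$ is not full and
\[
\dW(\mu_j,\mu_j')\le C\,\Delta(\mu_\ell*\cdots*\mu_1)^a\qquad\text{for all }j.
\]
If the $\mu_j$ are all equal, the $\mu_j'$ can be chosen all equal. The exponent $a$ depends only on $G$, on $\ell$, and on the number and degrees of the polynomials that describe $K$.
\end{prop}

\begin{proof}
For non-empty compact sets $X_1,\dots,X_\ell\subset K$ put
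\[
e(X_1,\dots,X_\ell)=\min_{\|P\|=1}\ \max_{g_j\in X_j}|P(g_\ell\cdots g_1)| .
\]
This is continuous in the Hausdorff topology, and it vanishes exactly when $X_\ell\cdots X_1$ is not full. To a non-negative quadratic form $Q$ on $\cP$, and to a subspace $E\subset\cP^*$, associate the compact sets
\[
X(Q)=\{g\in K:P(g)^2\le Q(P)\text{ for all }P\in\cP\},\qquad Y(E)=\{g\in K:\mathrm{ev}(g)\in E\}.
\]
Call $(E_1,\dots,E_\ell)$ \emph{degenerate} if the $Y(E_j)$ are non-empty and $e(Y(E_1),\dots,Y(E_\ell))=0$. Such tuples exist, because a single point is not full.

Consider tuples $\mathbf Q=(Q_1,\dots,Q_\ell)$ for which all $X(Q_j)$ are non-empty. Define
\[
f(\mathbf Q)=\inf_{(E_j)\text{ degenerate}}\ \max_j\ \max_{g\in X(Q_j)}\dist(g,Y(E_j)),
\]
\[
\psi(s)=\sup\big\{f(\mathbf Q):e(X(Q_1),\dots,X(Q_\ell))\le s\big\}.
\]
The function $\psi$ is bounded, and it is semialgebraic by the Tarski--Seidenberg theorem~\cite{BCR}.

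We claim that $\psi(s)\to0$ as $s\to0$. Otherwise there is a sequence of tuples $\mathbf Q$ along which $e$ tends to $0$ while $f$ stays bounded below. Passing to a subsequence, the sets $X(Q_j)$ converge to compact sets $X_j$, and $e(X_1,\dots,X_\ell)=0$. Put $E_j=\langle X_j\rangle$. For $P\in\cP$, the value $P(g_\ell\cdots g_1)$ is linear in each $\mathrm{ev}(g_j)$. So $(E_1,\dots,E_\ell)$ is degenerate. Since $X_j\subset Y(E_j)$, the function $f$ tends to $0$ along the subsequence, a contradiction.

By quantifier elimination, the graph of $\psi$ lies in a real algebraic curve whose degree is bounded in terms of the data listed in the statement. The Puiseux expansion at $0$ then gives $\psi(s)\le Cs^{a_0}$, with $a_0>0$ depending only on those data.

Now let $\Delta=\Delta(\mu_\ell*\cdots*\mu_1)$. If $\Delta=0$, take $\mu_j'=\mu_j$. If $\Delta\ge(2r)^{-\ell}$, take a fixed Dirac mass. In the remaining case put
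\[
R=\Delta^{-1/\ell}>2r,\qquad Q_j(P)=R\int P^2\,d\mu_j .
\]
Let $(P_k)$ be an orthonormal basis of the image of $\cP$ in $L^2(\mu_j)$. For $g\in\supp\mu_j$ and $P\in\cP$,
\[
P(g)^2\le\Big(\sum_kP_k(g)^2\Big)\int P^2\,d\mu_j .
\]
The sum (the reciprocal of the Christoffel function) has integral at most $r$. By Markov's inequality, $\mu_j(X(Q_j))\ge1-r/R$.

If $g_j\in X(Q_j)$ for all $j$, we may apply the definition of $X(Q_j)$ in one variable at a time, to get
\[
P(g_\ell\cdots g_1)^2\le R^\ell\int P^2\,d(\mu_\ell*\cdots*\mu_1).
\]
Hence $e(X(Q_1),\dots,X(Q_\ell))\le R^{\ell/2}\Delta=\Delta^{1/2}$. So there is a degenerate tuple $(E_j)$ such that every point of $X(Q_j)$ lies within $C\Delta^{a_0/2}$ of $Y(E_j)$. Let $\mu_j'$ be the image of $\mu_j$ under a Borel nearest point map $K\to Y(E_j)$. The product of the supports of the $\mu_j'$ is not full, and
\[
\dW(\mu_j,\mu_j')\le C\Delta^{a_0/2}+C\Delta^{1/\ell}.
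\]

When the $\mu_j$ are all equal, run the same argument using only tuples with $Q_1=\dots=Q_\ell$ and $E_1=\dots=E_\ell$.
\end{proof}

% ----------------------------------------------------------------------
\section{Proof of the main results}\label{sec:proof}

\subsection{Passing to blocks}

The following statement combines the last two sections.

\begin{prop}\label{prop:block}
Let $G$, $K$ and $\ell$ be as in Proposition~\ref{prop:loj}. Let $g_1,g_2,\dots$ be independent, with laws $\mu_n$ supported in $K$, and let $\eta>0$. Assume that, for every $k\ge0$, the set $\supp\mu_\ell'\cdots\supp\mu_1'$ is full whenever the $\mu_j'$ are probability measures on $K$ with $\dW(\mu_j',\mu_{k\ell+j})<\eta$. If the $\mu_n$ are all equal, assume this only for $\mu_1'=\dots=\mu_\ell'$.

Then the matrices $\rho_i(g_{k\ell+\ell}\cdots g_{k\ell+1})$ are $c\,\eta^{B}$-nondegenerate, and \eqref{eq:main} holds with $\kappa=c\,\eta^B$, for every $i$ for which $\rho_i$ is defined. Here $B$ depends only on the same data as the exponent $a$.
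\end{prop}

\begin{proof}
The hypothesis forces $\eta$ to be bounded in terms of $K$, since Dirac masses violate it. By Proposition~\ref{prop:loj}, the law of each block satisfies $C\Delta^a\ge\eta$. Lemma~\ref{lem:nd}, applied to the compact set $K^\ell$, gives the nondegeneracy. Theorem~\ref{thm:crit} and \eqref{eq:wedge} then give \eqref{eq:main} when $n$ is a multiple of $\ell$. An incomplete block changes $\log(\sigma_i/\sigma_{i+1})$ by a bounded amount. As \eqref{eq:main} is trivial for $\kappa n\le1$, this is absorbed by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
Enlarge $K$ to a set $\{g:\|g\|,\|g^{-1}\|\le\Theta\}$. It is semialgebraic, with a description whose complexity does not depend on $\Theta$. Take $\ell=r$.

In Theorem~\ref{thmB}, a measure at distance less than $\eta$ from $\mu_n$ is not in $\cN^*$. So Lemma~\ref{lem:full}(i) verifies the hypothesis of Proposition~\ref{prop:block}.

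In Theorem~\ref{thmA} we may assume that $\eta=\dW(\mu,\cN)>0$, and then Lemma~\ref{lem:full}(ii) verifies that hypothesis. Letting $n\to\infty$ in \eqref{eq:main} gives $\lambda_i(\mu)-\lambda_{i+1}(\mu)\ge\kappa$.
\end{proof}

\subsection{Small noise}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We begin with an observation about a noise $(X_n)$ in a space of dimension $p$. Choose affinely independent points $\bar x_0,\dots,\bar x_p$ in the support of $X_1$. Choose $\varrho>0$ so small that the closed balls of radius $2\varrho$ around them contain only affinely independent tuples. Let $\pi>0$ be the least mass that the law of $X_1$ gives to a ball $B(\bar x_j,\varrho)$.

Let $\mu'$ be a measure whose distance to the law of $A+\varepsilon X_1$ is less than $\pi\varrho\,\varepsilon$. Testing against the functions $\max\big(0,2\varrho\varepsilon-\|\cdot-A-\varepsilon\bar x_j\|\big)$, we see that
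\begin{equation}\label{eq:points}
\supp\mu'\text{ contains points }A+\varepsilon x_j\text{ with }\|x_j-\bar x_j\|\le2\varrho,\qquad j=0,\dots,p .
\end{equation}

(i) For $\varepsilon_0$ small, all the $g_n$ lie in a fixed compact subset of $G$. By Theorem~\ref{thmB}, it suffices to show that \eqref{eq:points} with $A\in K$ implies $\mu'\notin\cN^*$. Put
\[
s_j=(A+\varepsilon x_0)^{-1}(A+\varepsilon x_j),\qquad\text{so that}\quad\log s_j=\varepsilon A^{-1}(x_j-x_0)+O(\varepsilon^2).
\]
For $\varepsilon_0$ small these logarithms span $\mathfrak{gl}(d,\R)$. A subspace of $\mathfrak{pgl}(d,\R)$ invariant under every $\mathrm{Ad}(s_j)$ is invariant under every $\mathrm{ad}(\log s_j)=\log\mathrm{Ad}(s_j)$. So it is an ideal, and hence it is zero or everything.

Apply this to the Lie algebra of the Zariski closure of the group generated by the $s_j$ and the centre. If $\{s_j\}$ is not dense, it generates a finite subgroup of $\mathrm{PGL}(d,\R)$. By the Zassenhaus--Kazhdan--Margulis theorem~\cite[Theorem~8.16]{Rag}, for $\varepsilon_0$ small the images of the $s_j$ then lie in a connected nilpotent Lie subgroup. Its Lie algebra is again invariant and is not everything, so it is zero. Thus the $s_j$ are scalar, a contradiction.

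(ii) Let $K$ be the image under $T$ of a cube containing all possible values of $v_n+\varepsilon\omega_n$. The map $T$ is an isometry for the supremum norm on $\R^W$. By \eqref{eq:points}, a measure on $K$ at distance less than $\pi\varrho\,\varepsilon$ from the law of $g_n$ has support $T(V)$, where $V$ spans $\R^W$ affinely. The result follows from Lemma~\ref{lem:full}(iii) and Proposition~\ref{prop:block}, with $G=\Sp(2W,\R)$, $\ell=r^2$ and $\eta=\pi\varrho\,\varepsilon$.
\end{proof}

\begin{rmk}\label{rmk:power}
Let $\mu_\varepsilon$ be the law of $I+\varepsilon X_1$. We have just seen that $\dW(\mu_\varepsilon,\cN)\ge\dW(\mu_\varepsilon,\cN^*)\ge c\,\varepsilon$. On the other hand, all Lyapunov exponents of $\mu_\varepsilon$ are $O(\varepsilon)$. So the power laws in Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC}(i) cannot be replaced by functions that vanish more slowly than every power.
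\end{rmk}

\subsection{The H\"older exponent}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The sum $\lambda_1+\dots+\lambda_d$ is the integral of $\log|\det|$, so it is Lipschitz. For $i<d$, the sum $\lambda_1+\dots+\lambda_i$ is the top exponent of the image measure under $\rho_i$, and $\rho_i$ is Lipschitz on $K$. It is therefore enough to treat the top exponent of these image measures, which we still call $\mu$ and $\mu'$.

Let $\eta>0$ be the distance from the original measure to $\cN$. Let $h$ be a product of $k$ independent blocks of length $\ell=r$. By Proposition~\ref{prop:block} the blocks are $c\,\eta^B$-nondegenerate. Their transposes satisfy (N1) as well, so Proposition~\ref{prop:loss} applies to $h^T$. For unit vectors $x,y$,
\[
|\sin\angle(hx,hy)|\le\exp\big(-\gamma_2(h)+\loss(x^T,h^T)+\loss(y^T,h^T)\big).
\]
Theorem~\ref{thm:crit} and Proposition~\ref{prop:loss} give
\begin{equation}\label{eq:mix}
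\EE|\sin\angle(hx,hy)|\le3e^{-\kappa k}+18e^{-\kappa k/(4L)}+e^{-\kappa k/2}\le Ce^{-\kappa'k},
\end{equation}
where $\kappa'=c\,\eta^{B'}$ and $B'=B'(d)$.

Let $P_\mu$ be the Markov operator of $\mu$ on projective space, and let $\phi_\mu(x)=\int\log|gx|\,d\mu(g)$ for unit $x$. This function is Lipschitz. By Furstenberg's formula, $\lambda_1(\mu)=\int\phi_\mu\,d\nu$ for some $\mu$-stationary measure $\nu$. Let $\nu'$ be a $\mu'$-stationary measure that realises $\lambda_1(\mu')$ in the same way. The telescoping estimate of \cite[Lemma~4.1]{LV} states that, for some $C_K\ge2$ and all $n\ge1$,
\[
|\lambda_1(\mu')-\lambda_1(\mu)|\le C_K^{\,n}\,\dW(\mu',\mu)+\Big|\int P_\mu^n\phi_\mu\,d\nu'-\lambda_1(\mu)\Big| .
\]
Since $\lambda_1(\mu)=\int P_\mu^n\phi_\mu\,d\nu$, the last term is at most $Ce^{-\kappa'k}$ for $n=k\ell$, by \eqref{eq:mix}. The theorem is trivial unless $\dW(\mu',\mu)$ is small. In that case, let $k$ be the integer part of $|\log\dW(\mu',\mu)|/(2\ell\log C_K)$. This gives $|\lambda_1(\mu')-\lambda_1(\mu)|\le C\,\dW(\mu',\mu)^{c\kappa'}$, as required.
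\end{proof}

\end{document}
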